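\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\utype}{utype}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\ddiv}{div}
\def\Diff{\mathrm{Diff}(\mathbb C,0)}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\F{\mathcal F}
\def\O{\mathcal O}
\numberwithin{equation}{section}

\begin{document}

\title[Compact leaves and integrability]{Holonomy of compact leaves and Liouvillian integrability of codimension one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the holonomy of a single compact leaf decides whether a codimension one foliation on a projective manifold is integrable by quadratures. The foliation is transversely affine if and only if the holonomy is solvable. If the holonomy is virtually abelian, the foliation is defined by a closed rational $1$-form on a generically finite cover. In particular, formally linearizable holonomy is analytically linearizable, with no Diophantine condition. This answers two questions of Claudon, Loray, Pereira and Touzet. The main tool is an algebraization argument by reduction modulo $p$.
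\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a singular holomorphic foliation of codimension one on a complex projective manifold $X$. By a \emph{compact leaf} we mean a connected smooth invariant hypersurface $Y$ which avoids the singular set. Following the nearby leaves above the loops of $Y$ gives a representation
\[
\pi_1(Y)\longrightarrow \Diff ,
\]
whose image $G$ is the \emph{holonomy group} of $Y$.

For a Fuchsian linear differential equation, the monodromy group alone decides whether the equation can be solved by quadratures. The aim of this article is to prove that $G$ plays the same role for $\F$.

\subsection{Previous results}
If $G$ is finite, Reeb stability and the Darboux--Jouanolou theorem give a rational first integral. If $G$ is solvable, it preserves a formal affine structure on the transversal \cite{CM}. So $\F$ carries a formal transversely affine structure along $Y$, and the problem is to make it algebraic.

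Along a curve of positive self-intersection on a surface, formal meromorphic objects are always rational \cite{HM}. Extension theorems of this type underlie the integrability results of Camacho, Lins Neto and Sad \cite{CLS}. A compact leaf has numerically trivial normal bundle $N_Y$, and there extension fails. Blow up nine very general points on a plane cubic. The strict transform of the cubic is the polar set of closed logarithmic $1$-forms defined in a neighborhood \cite{Ue}, yet it is not a compact leaf of any global foliation \cite{Sad}.

Compact leaves of genus one on surfaces are described by Brunella \cite[Chapter 9]{Br}. The general problem was taken up by Claudon, Loray, Pereira and Touzet \cite{CLPT}, in terms of the Ueda type of $Y$. Recall that $\utype(Y)=\infty$ means that $\O_X(Y)$ is unitary flat on the formal neighborhood of $Y$. Put
\[
\mathbb A_k=\{z\mapsto az(1-bz^k)^{-1/k}\},\qquad
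\mathbb D_q=\langle z(1-z^q)^{-1/q},\,e^{i\pi/q}z\rangle\subset\mathbb A_q .
\]
We call $\F$ \emph{virtually closed} if its pull-back by some generically finite morphism from a projective manifold onto $X$ is defined by a closed rational $1$-form. We call $Y$ a \emph{fiber} if it is the support of a fiber of a fibration of $X$ over a curve. The next statement gathers \cite[\S1.3, Propositions 6.1, 7.2, 7.3]{CLPT}; items (2) and (3) are what the proof of Proposition 7.3 there establishes.

\begin{thm}\label{T:CLPT}
Let $Y$ be a compact leaf with holonomy group $G$.
\begin{enumerate}
\item If $G$ is abelian, then $\F$ is virtually closed, except possibly when $G$ is formally linearizable and $N_Y$ has infinite order. If $G$ is formally linearizable, then $\utype(Y)=\infty$.
\item Let $G$ be solvable and not abelian. Then $\F$ is transversely affine if $Y$ is a fiber, or if $\utype(Y)<\infty$ and $G$ is analytically conjugate to a subgroup of some $\mathbb A_k$.
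\item If $G$ is solvable and not abelian, $\utype(Y)<\infty$, and \textup{(2)} does not apply, then $G$ is formally conjugate to some $\mathbb D_q$.
\end{enumerate}
\end{thm}

The remaining cases are treated in \cite{CLPT} only under extra hypotheses on the normal bundle or the singularities of $\F$. They are left open in general as Questions 1.4 and 7.1. We settle both.

\subsection{Abelian holonomy}

\begin{THM}\label{THM:abelian}
Let $\F$ be a codimension one foliation on a projective manifold. If $\F$ has a compact leaf with virtually abelian holonomy, then $\F$ is virtually closed.
\end{THM}

On a non-compact manifold every representation in $\Diff$ is a holonomy representation, including those which are linearizable only formally. On a projective manifold small divisors never appear.

\begin{COR}\label{COR:lin}
If the holonomy of a compact leaf of a codimension one foliation on a projective manifold is formally linearizable, then it is analytically linearizable.
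\end{COR}

A related absence of small divisors, for neighborhoods of elliptic curves in compact surfaces, is proved in \cite[Theorem 1.6]{CFSTZ}. That result involves no global foliation, and we do not use it.

\subsection{Solvable holonomy}

\begin{THM}\label{THM:solvable}
Let $\F$ be a codimension one foliation on a projective manifold, with a compact leaf $Y$. The following are equivalent.
\begin{enumerate}
\item The holonomy group of $Y$ is solvable.
\item $\F$ is transversely affine.
\item $\F$ is transversely projective.
\end{enumerate}
\end{THM}

By Singer's theorem \cite{Si}, condition (2) means that $\F$ has a Liouvillian first integral. The new implication is $(1)\Rightarrow(2)$.

\subsection{The method}
The main case is that of a curve $C$ on a surface, with normal bundle $N$ of infinite order. We reduce modulo primes $p$ for which Bott's connection on $N$ has non-zero $p$-curvature. Then $N^j$ has no horizontal section until $j$ reaches $p$ times the order of the reduction of $N$, and this order tends to infinity. Consequently the formal structure has no $p$ in its denominators up to order $np$, for any $n$ given in advance.

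On the other hand, the reduction of $\F$ is defined by a closed rational $1$-form of degree $O(p)$. The gap between $np$ and $O(p)$ lets us compare the two objects by zero estimates. The Hodge index theorem then bounds the poles independently of $p$, and we can return to characteristic zero.

The closed form in characteristic $p$ is used in \cite[Theorem 6.2]{CLLPT}. Its divisor and its Cartier transform were studied by Mendson \cite{Me} and by Mendson and Pereira \cite{MP}. The opposite situation, in which $\F$ is $p$-closed for almost all $p$ and $G$ turns out to be finite, is treated by Liu \cite{Liu}.

The groups $\mathbb D_q$ need a different, analytic argument. It is a dimension count in the spirit of Sullivan's no wandering domain theorem and its foliated version \cite{GGS}.

\subsection{Structure of the article}
Section \ref{S:nbhd} collects the facts needed in characteristic zero, and Section \ref{S:modp} sets up the reduction modulo $p$. Linearizable holonomy is treated in Section \ref{S:lin}, non-abelian solvable holonomy with normal bundle of infinite order in Section \ref{S:solv}, and the groups $\mathbb D_q$ in Section \ref{S:exc}. The statements above are deduced in Section \ref{S:proofs}.

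\section{Neighborhoods of compact leaves}\label{S:nbhd}

\subsection{Formal transverse structures}\label{SS:formal}
Set $L=N_\F\otimes\O_X(-Y)$. Then $L^{-1}\subset\Omega^1_X(\log Y)$, and the residue trivializes $L_{|Y}$. An \emph{affine structure} for $\F$ assigns to each local generator $\omega$ of $L^{-1}$ a meromorphic $1$-form $\eta=\eta_\omega$ such that
\begin{equation}\label{E:affine}
d\omega=\eta\wedge\omega,\qquad d\eta=0,\qquad \eta_{f\omega}=\eta_\omega+\frac{df}{f}.
\end{equation}
The foliation is \emph{transversely affine} if it has a rational affine structure. In that case $c_1(L)$ is the class of the residue divisor of $\eta$ \cite{CP}.

We consider two situations, in which the formal classification \cite[Theorem 5.2]{CLPT} provides formal local first integrals $z$ vanishing on $Y$.
\begin{itemize}
\item[(L)] $G$ is formally linearizable. The forms $dz/z$ glue to a closed formal section $\tau$ of $L^{-1}$ with residue $1$. Conversely, such a section linearizes $G$.
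\item[(A)] $G$ is solvable and not abelian, hence formally conjugate to a subgroup of some $\mathbb A_k$. Assigning $\eta=k\,dz/z$ to $\omega=dz/z$ defines a formal affine structure, logarithmic with residue $k\ge1$.
\end{itemize}
In case (A) there is no other formal meromorphic affine structure along $Y$. Indeed, the difference of two would be a $G$-invariant $1$-form, and $G$ would be abelian.

\subsection{Ueda theory}
We use the following results of Neeman \cite{Ne}, in the form given in \cite[Theorems 1.3 and 4.4, Proposition 2.7]{CLPT}.

\begin{thm}\label{T:Neeman}
Let $Y\subset X$ be a smooth connected hypersurface with numerically trivial normal bundle.
\begin{enumerate}
\item If $N_Y$ is torsion and $\utype(Y)=\infty$, then $Y$ is a fiber.
\item Suppose that $N_Y$ has infinite order, that $\utype(Y)=\infty$, and that a positive power of $N_Y$ is the restriction of a numerically trivial line bundle on $X$. Then some effective divisor disjoint from $Y$ is numerically equivalent to a positive multiple of $Y$.
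\item If $Y$ is not a fiber, then $\Pic^\tau(X)\to\Pic(Y)$ has finite kernel.
\end{enumerate}
\end{thm}

The next lemma is a variant of \cite[Propositions 6.8 and 7.4]{CLPT}.

\begin{lemma}\label{L:num}
Assume that $Y$ is not a fiber. Let $\tau$ be a nowhere vanishing formal section of $L^{-1}(kY)^{\otimes r}$ along $Y$. If $L-kY$ is numerically equivalent to a $\Q$-divisor disjoint from $Y$, then some power of $\tau$ is rational.
\end{lemma}

\begin{proof}
For some $m$ we have $L^{-1}(kY)^{\otimes rm}=\O_X(D)\otimes M$, with $D$ disjoint from $Y$ and $M$ numerically trivial. As $M_{|Y}$ is trivial, $M$ is torsion, and after increasing $m$ it is trivial. We get a rational section with no zero or pole near $Y$. Its quotient by $\tau^m$ is a formal function along $Y$. A non-constant formal function would make $N_Y$ torsion and $\utype(Y)$ infinite, so that $Y$ would be a fiber. Hence the quotient is constant.
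\end{proof}

\subsection{Curves disjoint from the leaf}\label{SS:curves}
From here to the end of Section \ref{S:solv}, $X=S$ is a surface and $Y=C$ is a curve. We assume that \emph{$N=N_C$ has infinite order and $\utype(C)=\infty$}. We say that $N$ \emph{extends} if a positive power of $N$ is the restriction of a numerically trivial line bundle on $S$.

\begin{lemma}\label{L:E}
The irreducible curves disjoint from $C$ are numerically independent, so their union is a divisor $E$, possibly empty. If $N$ extends, some effective divisor $E_0$ supported on $E$ is numerically equivalent to $aC$, with $a$ a positive integer. If $N$ does not extend, $E$ is negative definite.
\end{lemma}

\begin{proof}
A numerical relation among such curves is the residue divisor of a non-zero logarithmic $1$-form $\alpha$ with imaginary periods. The pluriharmonic function $\operatorname{Re}\int\alpha$ is constant on $C$. So $\alpha$ has a primitive near $C$ which vanishes on $C$. The leading term of this primitive trivializes a power of $N$, a contradiction.

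The second assertion is Theorem \ref{T:Neeman}(2). If $E$ is not negative definite, the Hodge index theorem gives a divisor supported on $E$ which is numerically equivalent to a non-zero multiple of $C$. Then $N$ extends.
\end{proof}

After blowing up points of $E$, we assume that $E$ has simple normal crossings.

\begin{lemma}\label{L:forms}
Assume that $N$ does not extend. Let $\theta$ be a rational $1$-form with poles in $E$, such that $d\theta$ has at most simple poles. Then $\theta$ is regular.
\end{lemma}

\begin{proof}
The complex of analytic sheaves $\Omega^\bullet(*E)/\Omega^\bullet(\log E)$ is exact. So the class of $\theta$ is $df$, for a global section $f$ of $\O(*E)/\O$. If $f$ had a polar divisor $D\neq0$, it would be a section of $\O_D(D)$ generating at the generic points, and we would get $D^2\ge0$. Hence $f=0$ and $\theta$ is logarithmic. Its residues give a numerical relation among the components of $E$, so they vanish.
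\end{proof}

\section{Reduction modulo $p$}\label{S:modp}

Let $I$ be the ideal of $C$, and let $C_m$ be the subscheme defined by $I^m$. Congruences between differential forms modulo $I^m$ are taken in $\Omega^\bullet_S(\log C)$, where $d$ respects them. The foliation is given by
\[
\omega\in H^0(S,\Omega^1_S(\log C)\otimes L)\qquad\text{and}\qquad v\in H^0(S,T_S\otimes K_\F).
\]
We use the same letters for their local representatives. Fix a very ample divisor $H$ with $H\cdot C\ge g(C)$, and write $\deg W=H\cdot W$.

\subsection{Generic sequences}
Choose a finitely generated ring $R\subset\C$ over which the following are defined: $S$, $C$, $\F$, $H$, the components of $E$, generators of the N\'eron--Severi group, and the Albanese maps of $C$ and $S$. We invert an element of $R$ so that all of these have good reduction, and so that the regular $1$-forms on every fiber of $C$ or $S$ come from the Albanese variety. For a closed point $s\in\Spec R$ of characteristic $p$, let $S_s$ be the fiber over $\overline{\mathbb F}_p$. We keep the same notation for the reductions of the other objects.

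A sequence of closed points is \emph{generic} if every proper closed subset of $\Spec R$ contains only finitely many of its terms. Every Zariski dense set of closed points contains a generic sequence, and $p\to\infty$ along it. We let $s$ run through such a sequence, and we pass to subsequences freely. ``Almost all'' means all but finitely many terms. ``Bounded'' means bounded independently of $s$, and $c$ denotes various constants independent of $s$. Three standard facts will be used.

\begin{itemize}
\item[(F1)] A constructible property of the fibers holds over $\C$ if it holds for infinitely many $s$. If it holds over $\C$, it holds for almost all $s$. This applies to linear equations in the sections of fixed coherent sheaves. Since $\Pic^\tau$ is of finite type over $R$, it also applies to the property that a given power of $N$ is the restriction of a numerically trivial bundle.
\item[(F2)] Effective divisors $Z_s\subset S_s$ of bounded degree are parametrized by a scheme of finite type over $R$. Hence $h^1(S_s,M(-Z_s))$ is bounded for each fixed line bundle $M$. Along a subsequence, $Z_s$ is numerically equivalent to the reduction of a fixed divisor of $S$. If the $Z_s$ are disjoint from $C$, then by (F1) almost all of them are supported on $E$.
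\item[(F3)] Let $W\ne C$ be an irreducible curve in $S_s$ and let $M$ be a line bundle. A section of $M_{|W}$ or of $\Omega^1(\log C)\otimes M_{|W}$ which vanishes on $W\cap C_m$ is zero as soon as
\[
m\,C\cdot W>M\cdot W+c_0\deg W .
\]
Here $c_0\ge0$ is chosen so that $\Omega^1(\log C)$ is a subbundle of a sum of copies of $\O(c_0H)$.
\end{itemize}

\subsection{Choice of the primes}
Let $\Car$ be the Cartier operator on closed rational $1$-forms \cite[\S7]{Ka}. It is additive, preserves regularity and commutes with pull-back. It satisfies $\Car(f^p\alpha)=f\Car\alpha$, $\Car(df/f)=df/f$, and
\begin{equation}\label{E:cartier}
(\Car\alpha)(\partial)^p=\alpha(\partial^p)-\partial^{p-1}(\alpha(\partial))
\end{equation}
for every derivation $\partial$. For a flat connection $d+\alpha$ on a line bundle, the form $\alpha-\Car\alpha$ is globally defined, and the $p$-curvature is $\partial\mapsto(\alpha-\Car\alpha)(\partial)^p$. We call $\alpha-\Car\alpha$ the \emph{$p$-curvature form}. Let $\vartheta\in H^0(C_s,\Omega^1)$ be the $p$-curvature form of Bott's connection on $N^{-1}$.

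We need the Grothendieck--Katz conjecture in rank one, which is a theorem \cite{CC,An,Bo}. It says that a flat line bundle on a smooth $R$-scheme has finite monodromy if its $p$-curvature vanishes at all closed points of a dense open subset of $\Spec R$.

\begin{lemma}\label{L:primes}
There is a generic sequence along which $\vartheta\neq0$. If $N$ does not extend, it can be chosen so that $\vartheta$ is never the restriction of a regular $1$-form on $S_s$.
\end{lemma}

\begin{proof}
The first claim follows from the theorem just quoted, because $N$ is not torsion. For the second, view the flat bundle $N^{-1}$ as a flat bundle on $\Alb(C)$. Restrict it to the neutral component $A$ of the kernel of $\Alb(C)\to\Alb(S)$. The sequence $\Pic^0(S)\to\Pic^0(C)\to\Pic^0(A)$ is exact up to isogeny, so this restriction is not torsion. Thus $\vartheta_{|A}\ne0$ for a dense set of $s$. The forms coming from $S_s$ vanish on $A$.
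\end{proof}

We fix such a sequence from now on.

\subsection{The $p$-divisor}
Consider $\psi=\omega(v^p)\in H^0(S_s,L\otimes K_\F^{\,p})$. Near a point of $C$, take \'etale coordinates $(x,z)$ with $C=\{z=0\}$, $\omega=dz/z-a\,dx$ and $v=\partial_x+az\partial_z$. Then $\psi=a^p+v^{p-1}(a)$, so
\begin{equation}\label{E:psiC}
\psi_{|C}=\vartheta(v)^p\neq0 .
\end{equation}
Thus $v$ and $v^p$ form a basis of logarithmic vector fields at the generic point of $C$. They commute, and $\omega/\psi$ takes constant values on them. Therefore $\omega/\psi$ is closed, that is, $d\omega=(d\psi/\psi)\wedge\omega$. Contracting with $v$ shows that $v(\psi)/\psi$ is regular. Hence the non-invariant components of $\ddiv\psi$ have multiplicity divisible by $p$. Write
\[
\ddiv\psi=pZ+\Gamma+D .
\]
Here $Z$ collects the non-invariant components, $\Gamma$ the invariant components which meet $C$, and $D$ the invariant components disjoint from $C$. Let $\delta$ be the equation of $Z$, and set
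\[
B=K_\F(-Z),\qquad \phi=\psi/\delta^p\in H^0(S_s,L\otimes B^p).
\]
Then $\ddiv\phi=\Gamma+D$, and $\omega/\phi$ is closed. Since $\deg\ddiv\psi\le cp$, the degree of $Z$ is bounded. By (F2) we may assume that \emph{the numerical class of $B$ is the reduction of a fixed class of $S$}, also denoted $B$.

Let $f$ be a local equation of a component $\Gamma_0$ of $\Gamma$. Since $v(f)\in(f)$ and $v$ does not vanish on $C$, the vanishing orders of $f_{|C}$ are divisible by $p$. So $C\cdot\Gamma_0\geq p$, and by B\'ezout's inequality
\begin{equation}\label{E:gamma}
p/c\le\deg\Gamma_0\le cp\le c\,C\cdot\Gamma_0 .
\end{equation}
As $\Gamma\cdot C\le p\,K_\F\cdot C$, the multiplicities in $\Gamma$ are bounded. In particular they are prime to $p$ for almost all $s$.

\begin{lemma}\label{L:D}
If $N$ extends, then $D$ is supported on $E$ for almost all $s$.
\end{lemma}

\begin{proof}
Numerically trivial line bundles over $\overline{\mathbb F}_p$ are torsion. So a non-zero multiple of $E_0-aC$ is the divisor of a rational function $g$ on $S_s$. After extracting $p$-th roots we may assume that $dg\ne0$. Then $v(g)\neq0$, since otherwise $v^p(g)=0$ as well. Thus $v(g)/g$ is a non-zero section of $K_\F(E)$.

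Let $W$ be a component of $D$ which is not in $E$. Then $W\cdot E_0=0$, so $g$ is a non-zero constant on $W$. As $W$ is invariant, $v(g)/g$ vanishes on $W$. Hence $\deg W$ is bounded, and (F2) applies.
\end{proof}

\subsection{Reduction of the formal structure}
The following proposition is the key to both main theorems.

\begin{prop}\label{P:key}
Fix $n\ge1$. For almost all $s$ the following holds on $S_s$.
\begin{enumerate}
\item In case \textup{(L)}, there is a unique section $\tau=t\omega$ of $L^{-1}$ on $C_{pn}$ which is closed and has residue $1$. There is $h\in H^0(C_n,B)$ with
\begin{equation}\label{E:keyL}
t\phi\equiv h^p \mod I^{pn}.
\end{equation}
\item In case \textup{(A)}, there is a unique logarithmic solution $\eta$ of \eqref{E:affine} modulo $I^{pn}$ with residue $k$. There is $h\in H^0(C_n,B)$ with
\begin{equation}\label{E:keyA}
\phi\,\eta-d\phi\equiv h^p\omega \mod I^{pn}.
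\end{equation}
\end{enumerate}
In both cases $h_{|C}\ne0$, and the sections $h$ for different $n$ are compatible.
\end{prop}

\begin{proof}
For almost all $s$, the bundles $N,\dots,N^n$ are non-trivial on $C_s$. We claim that then \emph{a closed section of $L^{-1}$ on $C_{pn}$ with zero residue vanishes}, over any extension of $\overline{\mathbb F}_p$.

Otherwise it has a leading term $t_j(x)z^j\omega$ with $1\le j<pn$. Closedness gives $t_j'+jat_j=0$ on $C$, so $t_jz^j$ is a horizontal section of $N^{-j}$. Hence $j\vartheta=0$, and $j=pj'$ with $1\le j'<n$. Now $t_j'=0$, so $t_j$ is a $p$-th power. Its root is a non-zero section of the degree zero bundle $N^{-j'}$, which is impossible. This proves the claim, and with it uniqueness.

We turn to existence. The forms $\tau$ and $\eta$ are global sections on $C_{pn}$ of vector bundles defined over $R$. For $\eta$ this is the extension of $\O$ by $\Omega^1(\log C)$ whose splittings are the logarithmic connections on $L$. They solve inhomogeneous linear systems defined over $R$. These systems have a solution over $\C$, hence one over the fraction field $K$ of $R$.

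Choose a discrete valuation ring of $K$ dominating the local ring at $s$. If the solution were not integral, we could multiply it by the least power of the uniformizer which makes it integral, and then reduce. The result would be a non-zero solution of the homogeneous system. In both cases this is a closed section of $L^{-1}$ with zero residue, contrary to the claim. So the solution is integral and can be reduced. By linearity there is then a solution over $\overline{\mathbb F}_p$.

In case (L) put $F=t\phi$. In case (A) we have $(\phi\eta-d\phi)\wedge\omega\equiv0$, and we define $F$ by $\phi\eta-d\phi\equiv F\omega$. In both cases $F$ is a section of $B^p$ on $C_{pn}$, and $F\omega/\phi$ is closed at the generic point of $C$. There $v(F)\equiv0$, hence $v^p(F)\equiv0$, hence $\partial_xF\equiv z\partial_zF\equiv0$ modulo $I^{pn}$. These congruences hold everywhere, because $C_{pn}$ has no embedded points.

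Write $F=\sum_{0\le i,j<p}F_{ij}^{\,p}\,x^iz^j$. The congruences give $F_{ij}\in I^n$ for $(i,j)\ne(0,0)$. So $F\equiv h^p$, and $h$ is unique modulo $I^n$. Finally, taking residues shows that $h^p$ is a non-zero multiple of $\phi$ on $C$.
\end{proof}

\section{Linearizable holonomy}\label{S:lin}

\begin{prop}\label{P:lin}
In case \textup{(L)}, the bundle $L$ is numerically equivalent to a $\Q$-divisor supported on $E$. Consequently some power of $\tau$ is rational.
\end{prop}

\begin{proof}
We first show that $\Gamma=0$ for almost all $s$. Let $\Gamma_0=\{f=0\}$ be a component of $\Gamma$ of multiplicity $m$, and write $\phi=f^m\phi_0$. By \eqref{E:keyL} we have $d(t\phi)\equiv0$. Now $t$ is a unit, $m$ is prime to $p$, and $f$ is not a zero divisor modulo $I^{pn}$. It follows that $\phi_0\,df$ vanishes on $\Gamma_0\cap C_{pn}$.

But $\phi_0\,df$ is a non-zero section of $\Omega^1(\log C)\otimes M_{|\Gamma_0}$, where $M=\O(\Gamma+D-(m-1)\Gamma_0)$. B\'ezout's inequality gives $M\cdot\Gamma_0\le cp^2$, with $c$ independent of $n$. On the other hand $pn\,C\cdot\Gamma_0\ge np^2$. For $n$ large this contradicts (F3).

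So $\phi$ does not vanish on $C$, and $h$ trivializes $B_{|C}$. Moreover
\begin{equation}\label{E:LB}
L\otimes B^p\simeq\O(D).
\end{equation}
We claim that $D$ is supported on $E$ for almost all $s$. If $N$ extends, this is Lemma \ref{L:D}. Assume that it does not.

Intersect \eqref{E:LB} with an ample class of $S$, and let $p\to\infty$. This shows that the class $B$ is pseudo-effective on $S$. Since $B\cdot C=0$, the Hodge index theorem shows that its Zariski decomposition has the form $\lambda C+Q$, with $Q$ supported on $E$ and $\lambda\in\Q$. On $S_s$, a fixed multiple $r(\lambda C+Q-B)$ is a numerically trivial line bundle which restricts to $N^{r\lambda}$. By (F1) this forces $\lambda=0$. Hence $D$ is numerically equivalent to $L+pQ$.

As $E$ is negative definite, there is a $\Q$-divisor $H'=H+\sum e_iE_i$, with $e_i\ge0$, orthogonal to all the components $E_i$ of $E$. Then $H'\cdot D=H'\cdot L$ is bounded. Also $H'\cdot W\ge\deg W$ for every irreducible curve $W$ not in $E$. So the components of $D$ outside $E$ have bounded degree, and the claim follows from (F2).

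Specialization preserves intersection numbers. Therefore, on $S$, the class $L+pB$ lies in the span of the $E_i$ for at least two different primes $p$. Hence so does $L$. The last assertion follows from Lemma \ref{L:num}.
\end{proof}

\section{Solvable holonomy}\label{S:solv}

We keep the assumptions of \S\ref{SS:curves} and prove the following.

\begin{prop}\label{P:solv}
In case \textup{(A)}, the foliation $\F$ is transversely affine.
\end{prop}

The roles are now reversed: $\Gamma$ is not zero, and we use it to make $h$ rational.

\subsection{Rationality of $h$}

\begin{lemma}\label{L:nonzero}
For almost all $s$ we have $\Gamma\ne0$. Hence $B\cdot C=\Gamma\cdot C/p>0$.
\end{lemma}

\begin{proof}
If $\Gamma=0$, then $\eta-d\phi/\phi$ is a closed section of $L^{-1}$ on $C_{pn}$ with residue $k$. Suppose that this happens for infinitely many $s$. By (F1), there is then over $\C$ a closed section of $L^{-1}$ with residue $1$ on every $C_m$. These sections are unique, because $H^0(C,N^{-j})=0$ for $j\geq1$. So they define a formal section which linearizes $G$. But $G$ is not abelian.
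\end{proof}

\begin{lemma}\label{L:pade}
For almost all $s$ there is a rational section $h_*$ of $B$ with the following properties.
\begin{enumerate}
\item Its polar divisor has bounded degree and is disjoint from $C$.
\item $h_*=h$ on $C$.
\item The twisted form $d\phi+h_*^p\omega$ vanishes along every component of $\Gamma$.
\end{enumerate}
Moreover $h_*$ vanishes on no component of $\Gamma$, and $\Gamma$ is reduced.
\end{lemma}

\begin{proof}
Fix an integer $\ell$. For $b\geq0$ and $n\ge b+\ell$, multiplication by $h$ and the coboundary give maps
\[
H^0(S_s,H+bC)\to H^0(C_{b+\ell},H+B+bC)\to H^1(S_s,H+B-\ell C).
\]
By (F2), the dimension of the last space is bounded independently of $s$ and $b$. By Riemann--Roch and $H\cdot C\ge g(C)$, the dimension of the first tends to infinity with $b$, uniformly in $s$. So for some $b=b(\ell)$ and almost all $s$ there are sections $P_1\ne0$ of $H+bC$ and $P_0$ of $H+B+bC$ with
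\begin{equation}\label{E:pade}
P_1h\equiv P_0\mod I^{b+\ell}.
\end{equation}

Let $\Gamma_0$ be a component of $\Gamma$. Since $\phi$ vanishes on $\Gamma_0$, the expression $P_1^p\,d\phi+P_0^p\,\omega$ defines a section of
\[
\Omega^1(\log C)\otimes L\otimes\O(H+B+bC)^p_{\ |\Gamma_0}.
\]
By \eqref{E:keyA} and \eqref{E:pade}, it vanishes on $\Gamma_0\cap C_{p(b+\ell)}$. According to (F3), it is zero if
\[
p\ell\,C\cdot\Gamma_0>(L+pH+pB)\cdot\Gamma_0+c_0\deg\Gamma_0 .
\]
The right side is at most $cp\deg\Gamma_0$. By \eqref{E:gamma}, the inequality holds for all $\ell\geq\ell_0$, with $\ell_0$ independent of $s$.

Since $\deg\Gamma_0\to\infty$, a non-zero section of a line bundle of bounded degree cannot vanish on $\Gamma_0$. In particular $P_1$ does not, and $P_0/P_1$ satisfies (3). Let $h_*=P_0/P_1$ be the quotient obtained for $\ell=\ell_0$. Its polar divisor has bounded degree.

For any fixed $\ell\geq\ell_0$, the corresponding quotient agrees with $h_*$ on $\Gamma_0$, by (3). So it equals $h_*$ for almost all $s$, by the same remark on degrees. Now $P_1$ vanishes along $C$ to order at most $b+H^2$. Thus \eqref{E:pade} shows that, for every fixed $m$ and almost all $s$,
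\[
h_*\equiv h\mod I^m\quad\text{at the generic point of }C .
\]
This gives (2). Write $h_*=Q_0/Q_1$ in lowest terms. Then $Q_0\equiv Q_1h$ on all of $C_m$. If a component $W$ of the polar divisor met $C$, then $Q_0$ would vanish on $W\cap C_m$. As all degrees involved are bounded, (F3) would give $Q_{0|W}=0$ for $m$ large. This is absurd, and (1) follows.

Finally $h_*\neq0$ by (2), and its zero divisor has bounded degree. So $h_*$ does not vanish on $\Gamma_0$. By (3) neither does $d\phi$, and $\Gamma$ is reduced.
\end{proof}

\subsection{Bounding the poles}
Put
\[
\eta_*=\frac{d\phi}{\phi}+h_*^p\,\frac{\omega}{\phi}.
\]
This is a rational solution of \eqref{E:affine} on $S_s$. By Lemma \ref{L:pade}, it is regular along $\Gamma$ and has a logarithmic pole with residue $k$ along $C$. Its other poles lie on $D$ or on the polar divisor of $h_*$, and the latter is supported on $E$ by (F2). The $p$-curvature form of $\eta_*$ is
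\[
\theta=\eta_*-\Car\eta_*=h_*\theta_1,\qquad\text{where}\quad
\theta_1=h_*^{p-1}\frac{\omega}{\phi}-\Car\frac{\omega}{\phi}.
\]
Here $\theta_1$ is a rational section of $\Omega^1_S\otimes B^{-1}$. By \eqref{E:cartier},
\begin{equation}\label{E:delta}
\theta_1(v)=-\delta .
\end{equation}

\begin{lemma}\label{L:theta}
There is $e\geq1$ such that, for almost all $s$, the polar divisor of $\theta$ is at most $eE$.
\end{lemma}

\begin{proof}
The form $\theta$ is regular along $\Gamma$. It is also regular along $C$, since $\eta_*-k\,dz/z$ is regular there. As $h_*$ vanishes on none of these curves, $\theta_1$ is regular along them. It is clearly regular along all the other curves which meet $C$. So its polar divisor $\Theta$ is disjoint from $C$. By (F2), it suffices to bound $\deg\Theta$.

Let $J$ be the ideal of the singular scheme of $\F$, and let $\mu$ be its colength. Contraction with $v$ gives an exact sequence
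\[
0\to N_\F^{-1}\to\Omega^1_S\to J\otimes K_\F\to0 .
\]
Let $\sigma$ be the equation of $\Theta$. For a local section $f$ of $J$, choose a regular form $\alpha$ with $\alpha(v)=f\delta$. By \eqref{E:delta}, the regular form $\sigma(f\theta_1+\alpha)$ annihilates $v$. Its class modulo $\sigma$ does not depend on $\alpha$. We obtain a morphism
\[
J\longrightarrow M_{|\Theta},\qquad M=N_\F^{-1}\otimes B^{-1}(\Theta).
\]
It is surjective at the generic points of $\Theta$, by the definition of $\Theta$. Since $\Theta$ has no embedded points, it induces an injection $J\O_\Theta\to M_{|\Theta}$ with finite cokernel. Comparing Euler characteristics gives $M\cdot\Theta\ge-\mu$, that is,
\[
(N_\F+B)\cdot\Theta\le\Theta^2+\mu .
\]

By Lemma \ref{L:nonzero}, $(N_\F+B)\cdot C>0$. So we can write the fixed class $N_\F+B$ as $\lambda H+A$, with $\lambda>0$ and $A\cdot C=0$. The intersection form is negative semi-definite on $C^\perp$, so $(\Theta-A/2)^2\le0$. Therefore
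\[
\lambda\deg\Theta\le\mu+\Theta^2-A\cdot\Theta\le\mu-A^2/4 .\qedhere
\]
\end{proof}

If $\eta_*$ has a pole of order $r\geq2$ along a curve, then $\Car\eta_*$ has there a pole of order at most $\lceil r/p\rceil<r$. So $\theta$ has a pole of order exactly $r$. We conclude that
\begin{equation}\label{E:poles}
(\eta_*)_\infty\le C+eE+D',
\end{equation}
where $D'$ is the reduced sum of the components of $D$ which are not in $E$.

\subsection{Proof of Proposition \ref{P:solv}}
Suppose that $N$ extends. Then $D'=0$ by Lemma \ref{L:D}. So for almost all $s$ the linear system \eqref{E:affine} has a solution with polar divisor at most $C+eE$. By (F1) it has a solution over $\C$, and $\F$ is transversely affine.

It remains to exclude the case in which $N$ does not extend. Let $y$ be a local equation of a component of $E$, and take $p>e$. By \eqref{E:poles}, at the generic point of $\{y=0\}$ the closed form $y^p\eta_*$ is regular and pulls back to zero on this curve. The same is then true of $\Car(y^p\eta_*)=y\Car\eta_*$. In other words, $\Car\eta_*$ is logarithmic along $E$. Hence $d\theta=-d\Car\eta_*$ has at most simple poles.

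By Lemma \ref{L:forms} and (F1), applied to $H^0(\Omega^1(eE))$, the form $\theta$ is regular on $S_s$ for almost all $s$. Now restrict to $C$. Equations \eqref{E:delta}, \eqref{E:keyA} and \eqref{E:psiC} give
\[
\theta(v)^p=-(h\delta)^p=-k\psi=-k\,\vartheta(v)^p .
\]
So $\theta_{|C}=-k\vartheta$. This contradicts the choice made in Lemma \ref{L:primes}. \qed

\section{Exceptional holonomy}\label{S:exc}

In this section $C$ is a compact leaf on a projective surface $S$, with no assumption on its normal bundle.

\begin{prop}\label{P:exc}
If the holonomy group $G$ of $C$ is formally conjugate to $\mathbb D_q$, then it is analytically conjugate to $\mathbb D_q$.
\end{prop}

\subsection{The horn map}
Let $f,g\in G$ correspond to the two generators of $\mathbb D_q$. Since $g$ has finite order, we can choose an analytic coordinate in which $g(z)=e^{i\pi/q}z$. After rescaling $z$, the formal conjugacy gives a Laurent series $\hat w=z^{-q}+\cdots$ with $\hat w\circ f=\hat w-1$ and $\hat w\circ g=-\hat w$. We must show that $\hat w$ converges.

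We recall the \'Ecalle--Voronin description \cite[\S21]{IY}. For $j\in\mathbb Z/2q$, let $V_j$ be a small sector of opening $3\pi/2q$ bisected by $\arg z=\pi j/q$. On $V_j$ there is a unique holomorphic function $w_j$ asymptotic to $\hat w$ with $w_j\circ f=w_j-1$. By uniqueness, $w_{j+1}\circ g=-w_j$.

The function $u=\exp(2\pi iw_0)$ identifies the space of $f$-orbits in $V_0$ with $\C^*$. On $V_{-1}\cap V_0$ we have $w_{-1}=w_0+\varphi(u)$, where $\varphi$ is holomorphic at $0$ and $\varphi(0)=0$. Hence, on this sector,
\[
u\circ g=1/\mathfrak h(u),\qquad \mathfrak h(u)=u\,e^{2\pi i\varphi(u)} .
\]
If $\varphi=0$, then by symmetry all the $w_j$ glue, and $\hat w$ converges. So it is enough to prove that $\mathfrak h$ is linear. Let $\mathcal A$ be the algebra of Laurent polynomials $P$ such that
\begin{equation}\label{E:horn}
P(u)=P(1/\mathfrak h(u))\quad\text{near }u=0 .
\end{equation}

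\begin{lemma}\label{L:ML}
The principal parts at $0$ of the elements of $\mathcal A$ form a subspace of finite codimension in $u^{-1}\C[u^{-1}]$.
\end{lemma}

\begin{proof}
For $T$ large, the functional equation extends $w_0$ to an isomorphism from an $f$-invariant domain $\Sigma_0$ onto $\{\operatorname{Im}w>T\}$. The $2q$ domains $g^j\Sigma_0$ are disjoint, and they shrink to $0$ as $T\to\infty$. So $u$ extends to a $G$-invariant function $\tilde u$ on their union.

Cover $C$ by finitely many foliated charts whose transverse coordinates differ by elements of $G$. For $T$ large, $\tilde u$ then defines a first integral on a saturated open subset of $S\setminus C$ close to $C$. It takes values in $\{0<|u|<\epsilon\}$, where $\epsilon=e^{-2\pi T}$.

Let $\chi$ be a smooth function on $\mathbb R$ which equals $1$ near $0$ and vanishes on $[\epsilon/2,\infty)$. Given $\Pi\in u^{-1}\C[u^{-1}]$, the function $\Phi=\chi(|\tilde u|)\,\Pi(\tilde u)$ extends by zero to a smooth function on $S\setminus C$ which is constant on the leaves. In each chart, $\bar\partial\Phi=m(z)\,d\bar z$. The support of $m$ consists of $2q$ copies of a horizontal strip of the $w$-plane, and $|m|\le c\,|dw/dz|$. Hence
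\[
\int|m|\,dA_z\le c\int_{\rm strip}|w|^{-1-1/q}\,dA_w<\infty .
\]
So $\bar\partial\Phi$ extends to an $L^1$ form $\beta$ on $S$. It is $\bar\partial$-closed, because near $C$ it is locally pulled back from a disc.

Suppose that the class of $\beta$ in $H^1(S,\O_S)$ vanishes, and write $\beta=\bar\partial\xi$. In each chart, $\xi$ is the sum of a holomorphic function and the Cauchy transform of $m$, which depends only on $z$. So $v(\xi)\in H^0(S,K_\F)$. Both spaces are finite dimensional. Therefore, for $\Pi$ in a subspace of finite codimension, $\xi$ exists and $v(\xi)=0$.

For such $\Pi$, the function $\Phi-\xi$ is a holomorphic first integral on $S\setminus C$. Its restriction to the punctured transversal is $G$-invariant. So on $V_0$ it equals $P(u)$, where $P$ is holomorphic on $\C^*$ and satisfies \eqref{E:horn}.

Let $z\to0$ with $0\le\operatorname{Re}w_0\le1$ and $\operatorname{Im}w_0\to+\infty$. Then $\arg z\to-\pi/2q$, whereas the support of $m$ is tangent at $0$ to the rays $\arg z\in\frac\pi q\mathbb Z$. The distance from $z$ to this support is thus at least a fixed multiple of $|z|$. It follows that
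\[
P(u)-\Pi(u)=-\xi=O(|z|^{-1})=O\big(|\log|u||^{1/q}\big).
\]
So $P-\Pi$ is holomorphic at $0$. By \eqref{E:horn}, $P$ is also meromorphic at $\infty$. Hence $P\in\mathcal A$.
\end{proof}

\subsection{Proof of Proposition \ref{P:exc}}
By L\"uroth's theorem, the fraction field of $\mathcal A$ is $\C(\rho)$ for some rational function $\rho$. We may assume that $\rho$ has a pole at $0$. It satisfies \eqref{E:horn}, so it has a pole of the same order at $\infty$. By Lemma \ref{L:ML}, all large integers are pole orders at $0$ of elements of $\mathcal A$. Hence these two poles of $\rho$ are simple.

A non-constant element of $\mathcal A$ is a rational function of $\rho$ with a pole at $\rho=\infty$, and its only poles are $u=0$ and $u=\infty$. So $\rho$ has no other pole, and $\rho=a/u+b+a'u$ with $aa'\ne0$. Equation \eqref{E:horn} for $\rho$ now forces $u/\mathfrak h(u)=a/a'$. Thus $\mathfrak h$ is linear. \qed

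\section{Proofs of the main results}\label{S:proofs}

Let $S\subset X$ be a general complete intersection surface, with $S=X$ if $\dim X=2$. Then $C=S\cap Y$ is a compact leaf of $\F_{|S}$, and $\pi_1(C)\to\pi_1(Y)$ is surjective. So $C$ and $Y$ have the same holonomy group, and their normal bundles have the same order. Every rational affine structure for $\F_{|S}$ extends to one for $\F$, by \cite[Corollary A.3]{CLPT} and the remark following it.

\subsection{Non-abelian solvable holonomy}\label{SS:nonab}
We show that $\F$ is transversely affine in case (A). It suffices to work on $S$.
\begin{itemize}
\item If $\utype(C)<\infty$, apply Theorem \ref{T:CLPT}(2),(3) and Proposition \ref{P:exc}.
\item If $\utype(C)=\infty$ and $N_C$ is torsion, then $C$ is a fiber by Theorem \ref{T:Neeman}(1), and Theorem \ref{T:CLPT}(2) applies.
\item If $\utype(C)=\infty$ and $N_C$ has infinite order, apply Proposition \ref{P:solv}.
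\end{itemize}

\subsection{Proof of Theorem \ref{THM:abelian}}
By Theorem \ref{T:CLPT}(1), two cases remain.

(a) \emph{$G$ is formally linearizable and $N_Y$ has infinite order.} Then $Y$ is not a fiber. Let $\tau$ be as in (L), and put $k=0$ and $r=1$. We have $\utype(C)=\infty$, so Proposition \ref{P:lin} shows that the affine structure defined by $\tau$ is rational on $S$. Extend it to $X$. In a foliated chart an affine structure depends only on the transverse variable. So the extension agrees along $Y$ with the formal structure defined by $\tau$.

(b) \emph{$G$ is virtually abelian and not abelian.} We are in case (A). The linear part of $G$ is finite, because an abelian subgroup of finite index contains a non-trivial element tangent to the identity. If $Y$ is a fiber, a base change makes it a reduced fiber, and the resulting map is \'etale near $Y$. The normal bundle becomes trivial, and so does the finite linear part of the holonomy. The holonomy is then abelian, and Theorem \ref{T:CLPT}(1) applies.

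So assume that $Y$ is not a fiber. For a suitable $r$, the tensors $(z^{-k-1}dz)^{\otimes r}$ glue to a formal section $\tau$ of $L^{-1}(kY)^{\otimes r}$. By \S\ref{SS:nonab} and the uniqueness noted in \S\ref{SS:formal}, the formal affine structure is rational.

In both cases we have a rational affine structure with residue $k$ along $Y$, whose other polar components $W_i$ are disjoint from $Y$. Hence $c_1(L)-k[Y]$ is a complex linear combination of the classes $[W_i]$. All these classes are rational, so it is also a rational combination. By Lemma \ref{L:num}, some power of $\tau$ is rational. Extracting a root gives a rational $1$-form on a generically finite cover of $X$ which defines the pull-back of $\F$. This form is closed, because $\tau$ is locally a power of a closed form. \qed

\subsection{Proof of Corollary \ref{COR:lin}}
If $N_Y$ has infinite order, we have just seen that $\tau$ converges. An invariant convergent logarithmic $1$-form on the transversal linearizes $G$. If $N_Y$ is torsion, the linear part of $G$ is either finite or not unitary. In the first case $G$ is finite. In the second it is abelian and contains a contraction, and Koenigs' theorem applies. \qed

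\subsection{Proof of Theorem \ref{THM:solvable}}
$(1)\Rightarrow(2)$. For non-abelian $G$ this is \S\ref{SS:nonab}. For abelian $G$ it follows from Theorem \ref{THM:abelian}, since being transversely affine descends under dominant maps \cite[Proposition 2.9]{CP}.

$(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$ is a known local fact (compare \cite{To}), and we recall the argument. A projective structure gives a meromorphic germ $Q$ on the transversal such that
\[
(Q\circ\gamma)\,\gamma'^2+\mathcal S\gamma=Q\qquad\text{for all }\gamma\in G,
\]
where $\mathcal S$ is the Schwarzian derivative. Write $Q=bz^{-r}+\cdots$ with $r\ge2$, where $b\neq0$ if $r>2$. Let $\gamma=z+az^{n+1}+\cdots$ with $a\ne0$ and $n\geq1$. The lowest order terms give $2n+2=r$ if $r>2$, and $n^2=1-2b$ if $r=2$. So the non-trivial elements of $G$ have bounded order of tangency to the identity. By \cite[Theorem 5.6]{CLPT}, $G$ is solvable. \qed

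\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{CLS} C. Camacho, A. Lins Neto, P. Sad, \emph{Foliations with algebraic limit sets}, Ann. of Math. \textbf{136} (1992), 429--446.

\bibitem{CLLPT} D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira, F. Touzet, \emph{Complex codimension one singular foliations and Godbillon--Vey sequences}, Mosc. Math. J. \textbf{7} (2007), 21--54.

\bibitem{CM} D. Cerveau, R. Moussu, \emph{Groupes d'automorphismes de $(\C,0)$ et \'equations diff\'erentielles $ydy+\cdots=0$}, Bull. Soc. Math. France \textbf{116} (1988), 459--488.

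\bibitem{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang, \emph{Compact K\"ahler surfaces with semipositive anticanonical bundle}, arXiv:2609.26716.

\bibitem{CC} D. V. Chudnovsky, G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem{CLPT} B. Claudon, F. Loray, J. V. Pereira, F. Touzet, \emph{Compact leaves of codimension one holomorphic foliations on projective manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018); arXiv:1512.06623.

\bibitem{CP} G. Cousin, J. V. Pereira, \emph{Transversely affine foliations on projective manifolds}, Math. Res. Lett. \textbf{21} (2014), 985--1014.

\bibitem{GGS} \'E. Ghys, X. G\'omez-Mont, J. Saludes, \emph{Fatou and Julia components of transversely holomorphic foliations}, Monogr. Enseign. Math. \textbf{38} (2001), 287--319.

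\bibitem{HM} H. Hironaka, H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \emph{Lectures on analytic differential equations}, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.

\bibitem{Ka} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

\bibitem{Liu} Y. Liu, \emph{Holonomy and integrability of $p$-closed foliations}, arXiv:2608.26813.

\bibitem{Me} W. Mendson, \emph{Foliations on smooth algebraic surfaces over positive characteristic}, arXiv:2206.07076.

\bibitem{MP} W. Mendson, J. V. Pereira, \emph{Codimension one foliations in positive characteristic}, arXiv:2207.08957.

\bibitem{Ne} A. Neeman, \emph{Ueda theory: theorems and problems}, Mem. Amer. Math. Soc. \textbf{81} (1989), no. 415.

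\bibitem{Sad} P. Sad, \emph{Regular foliations along curves}, Ann. Fac. Sci. Toulouse Math. \textbf{8} (1999), 661--675.

\bibitem{Si} M. F. Singer, \emph{Liouvillian first integrals of differential equations}, Trans. Amer. Math. Soc. \textbf{333} (1992), 673--688.

\bibitem{To} F. Touzet, \emph{Sur les feuilletages holomorphes transversalement projectifs}, Ann. Inst. Fourier \textbf{53} (2003), 815--846.

\bibitem{Ue} T. Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. \textbf{22} (1983), 583--607.

\end{thebibliography}

\end{document}
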